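\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Multiple zeta values at large complex structure limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gamma conjecture expresses the asymptotics of periods of degenerating Calabi--Yau manifolds through the Gamma class of the mirror, and hence through Riemann zeta values. We show that this description does not extend to all large complex structure limits. In every dimension $n\ge 10$ we construct simply connected Calabi--Yau manifolds with one complex modulus and a semistable Hodge--Tate degeneration over $\bQ$ whose limit mixed Hodge structure is not given by any Gamma class. Moreover, every multiple zeta value occurs in the asymptotics of the periods of the holomorphic volume form of some such family, and every mixed Tate motive over $\bZ$ occurs in the limit mixed Hodge structure of some such family. No transcendence conjecture is used.
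\end{abstract}

\maketitle

\section{Introduction}

Let $\{Y_t\}$ be a degenerating family of Calabi--Yau manifolds which is mirror to a Calabi--Yau manifold $\check Y$ with K\"ahler class $\check\omega$. The Gamma conjecture \cite{Hos,Iri09,KKP} predicts that the periods of the volume form have the asymptotics
\begin{equation}\label{eq:gamma}
\int_{C_t}\Omega_t=\int_{\check Y}t^{-\check\omega}\cdot\widehat\Gamma_{\check Y}\cdot(2\pi i)^{\deg/2}\operatorname{ch}(\mathcal E)+O(t^\epsilon),
\end{equation}
where $\mathcal E$ is the $K$-class mirror to $C_t$. Formulas of this kind were proved for Batyrev mirrors by Iritani \cite{Iri11} and by Abouzaid--Ganatra--Iritani--Sheridan \cite{AGIS}. Yamamoto \cite{Yam24,Yam26} found that Gamma classes also govern the periods of toric hypersurfaces which are not Calabi--Yau. In the tropical proofs, the values $\zeta(k)$ arise from local corrections to tropical volumes, and no quantum cohomology is involved.

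This raises the question whether the shape of \eqref{eq:gamma} is common to all large complex structure limits. A positive answer would follow from the Gamma conjecture together with the expectation that every such limit has a mirror manifold (cf.\ \cite{Mor}). We show that the answer is negative. A Gamma class detects only an abelian quotient of the unipotent motivic Galois group of $\bZ$, whereas large complex structure limits detect the whole group.

\subsection{Main result}

\begin{definition}\label{df:pencil}
A \emph{maximal Calabi--Yau pencil} of dimension $n$ is a morphism $t\colon Z\to\bP^1$ from a smooth projective $(n+1)$-fold over $\bQ$, with fibers $Y_t$, such that:
\begin{enumerate}
\item The fiber $Y_0$ is a reduced simple normal crossing divisor, and $K_Z+Y_0\sim0$.
\item The general fiber is simply connected, and satisfies $h^{p,0}(Y_t)=0$ for $0<p<n$ and $h^1(Y_t,T_{Y_t})=1$.
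\item The limit mixed Hodge structure $H$ of $H^n(Y_t,\bQ)$ at $t=0$ is Hodge--Tate.
\end{enumerate}
\end{definition}

The general fiber is then a Calabi--Yau manifold in the strict sense, with one complex modulus. The logarithm $N$ of the monodromy satisfies $N^n\neq0$, and $t=0$ is a large complex structure limit of the full moduli space in the sense of \cite{Mor,Del}.

Let $\Omega_t$ be the quotient by $dt/t$ of a top form on $Z$ with divisor $-Y_0$. The class
\[
\Omega:=\lim_{t\to0}t^{-N/2\pi i}[\Omega_t]
\]
spans $F^nH_\bC$. We scale $\Omega_t$ by a constant so that the image of $\Omega$ in $\Gr^W_{2n}H_\bC$ is rational. For a flat family of rational cycles $\gamma_t$, regarded as a linear form $\gamma$ on $H$, one has
\begin{equation}\label{eq:asymp}
\int_{\gamma_t}\Omega_t=P_\gamma(\log t)+O(t^\epsilon),\qquad P_\gamma(z):=\gamma\bigl(e^{zN/2\pi i}\,\Omega\bigr).
\end{equation}
For a complex vector $v$ in a mixed Hodge structure, $\gen v$ denotes the smallest mixed Hodge substructure whose complexification contains $v$.

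\begin{definition}
Let $A=\bigoplus_jA^j$ be a finite-dimensional graded $\bQ$-vector space, $R\subset\operatorname{End}(A)$ a commutative graded subalgebra, and $c\in R\otimes\bC$ a sum of elements of negative degree. The filtrations $F^p=\bigoplus_{j\ge p}A^j_\bC$ and $W_{2p}=W_{2p+1}=\bigoplus_{j\le p}A^j_\bC$, with the rational structure $e^cA\subset A_\bC$, form a mixed Hodge structure. We say that such structures are \emph{of Gamma type}.
\end{definition}

The large radius limit of the quantum cohomology of $\check Y$, with its Gamma rational structure, is of Gamma type. Here $A^j=(2\pi i)^{n-j}H^{2n-2j}(\check Y,\bQ)$, the algebra $R=A$ acts by cup product, and $e^c$ is $\widehat\Gamma_{\check Y}$, multiplied by the exponential of a class of degree two if the mirror map has a constant term. Thus, if $\{Y_t\}$ has a mirror manifold for which the Hodge-theoretic Gamma conjecture \cite{Iri09,KKP} holds, then $\gen\Omega$ is a subquotient of a structure of Gamma type.

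\begin{theorem}\label{th:main1}
For every $n\ge10$ there is a maximal Calabi--Yau pencil of dimension $n$, with general fiber birational to
\begin{equation}\label{eq:example}
x(1-x)y(1-y)\,\xi_1\cdots\xi_n=t\,(1-xy),\qquad \xi_1+\dots+\xi_n=1,
\end{equation}
such that $\gen\Omega$ is not a subquotient of any mixed Hodge structure of Gamma type. In particular, this family has no mirror manifold for which the Hodge-theoretic Gamma conjecture holds.
\end{theorem}

Theorem \ref{th:main1} does not disprove the Gamma conjecture for pairs which are known to be mirror. It shows that the Gamma conjecture and the existence of mirror manifolds cannot both hold in general.

Let $\MT(\bZ)$ be the category of mixed Tate motives over $\bZ$. It is equivalent to the category of finite-dimensional graded modules over the free associative algebra
\[
\cU=\bQ\langle\sigma_3,\sigma_5,\sigma_7,\dots\rangle .
\]
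The part of degree $j$ of a module corresponds to $\Gr^W_{2j}$, and $\sigma_r$ has degree $-r$. Let $\mathbf M_m$ be the Hodge realization of the module $\cU/\cU^{<-m}$.

\begin{theorem}\label{th:main2}
For every $m\geq2$ and all sufficiently large $n$, there is a maximal Calabi--Yau pencil of dimension $n$ with a surjection of mixed Hodge structures
\[
\gen\Omega\longrightarrow\mathbf M_m(-n).
\]
\end{theorem}

\subsection{Multiple zeta values and mixed Tate motives}

We write $\zeta(k_1,\dots,k_r)=\sum_{l_1>\dots>l_r>0}l_1^{-k_1}\cdots l_r^{-k_r}$, where $k_1\geq2$.

\begin{corollary}\label{cr:mzv}
The pencils of Theorem \ref{th:main2} have the following properties.
\begin{enumerate}
\item If $j=k_1+\dots+k_r\le m$, then there is a rational cycle $\gamma$ for which the constant term in \eqref{eq:asymp} is
\[
P_\gamma(0)=\frac{\zeta(k_1,\dots,k_r)}{(2\pi i)^{j}}.
\]
\item Given an object of $\MT(\bZ)$, a Tate twist of its Hodge realization is a subquotient of $H$ when $m$ is large enough.
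\end{enumerate}
\end{corollary}

The obstruction in Theorem \ref{th:main1} is the Hodge-theoretic form of the commutator $[\sigma_3,\sigma_5]$, which is detected by the double zeta value $\zeta(3,5)$. The next statement shows that mixed Tate motives over $\bZ$ cannot produce such an obstruction below dimension ten.

\begin{proposition}\label{pr:sharp}
If a maximal Calabi--Yau pencil has dimension $n\le9$, and $H$ is the realization of an object of $\MT(\bZ)$, then $H$ is of Gamma type.
\end{proposition}

\subsection{Related work}

Asakura and Matsubara-Heo \cite{AM} consider the general problem of describing limit periods. For generic degenerations of projective hypersurfaces, they show that logarithms, Gamma values and Dirichlet $L$-values suffice. In dimension three, Schimannek \cite{Sch} and Katz--Klemm--Schimannek--Sharpe \cite{KKSS} study points of maximal unipotent monodromy whose proposed mirrors are non-commutative resolutions. Our obstruction is of a different kind. It vanishes whenever $H$ is generated from $\Omega$ by the logarithms of monodromy, as it is at those points.

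The closest earlier observation is due to Golyshev and Zagier \cite{GZ}, who found multiple zeta values numerically among the higher Frobenius constants of Ap\'ery's operator for $\zeta(3)$. These constants lie beyond the order of the operator. Bloch--Vlasenko \cite{BV} and Kerr \cite{Ker} interpreted them through Mellin transforms and unipotent extensions of variations of Hodge structure. We use the same principle, namely twisting by $g^s$ with $s$ nilpotent. The new point is that the twist can be realized inside smooth projective Calabi--Yau manifolds which have no other moduli.

Equation \eqref{eq:example} is the Hadamard product of the pencil behind Beukers' integrals \cite{Beu} with the Dwork pencil. For such products see \cite{DM,Ino}. The commutator in Section \ref{sc:proof1} is modelled on the one which multiplies $\zeta(3,5)$ in the five-point string amplitude of Schlotterer--Stieberger \cite{SS}. The relative cohomology in Section \ref{sc:proof2} is a variant of the motives of Goncharov--Manin \cite{GM}, chosen so that the ambient pair is log Calabi--Yau. The proof of Theorem \ref{th:main2} relies on Brown's theorem \cite{Bro}.

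\subsection{Organization of this article}

Section \ref{sc:hodge} collects facts on Hodge--Tate structures and motives. In Section \ref{sc:construction} we build maximal Calabi--Yau pencils from rigid log Calabi--Yau pairs, and in Section \ref{sc:limit} we compare their limits with the cohomology of the pairs. Theorems \ref{th:main1} and \ref{th:main2} are proved in Sections \ref{sc:proof1} and \ref{sc:proof2}. Section \ref{sc:example} gives the analogue of \eqref{eq:gamma} for a real cycle in \eqref{eq:example}. Section \ref{sc:last} contains the proofs of Corollary \ref{cr:mzv} and Proposition \ref{pr:sharp}.

\section{Hodge--Tate structures}\label{sc:hodge}

Mixed Hodge structures have rational coefficients. A Tate twist shifts the filtrations and leaves the rational vector space unchanged.

Let $U$ be a Hodge--Tate structure. Then $U_\bC=\bigoplus_jI^j(U)$ with $I^j(U):=F^j\cap W_{2j}$. Both $\{I^j\}$ and $\{\overline{I^j}\}$ split the weight filtration. Hence there is a unique automorphism $\tau_U$ of $U_\bC$ which maps each $I^j$ onto $\overline{I^j}$ and is the identity on $\Gr^W$. We write
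\[
\log\tau_U=\sum_{r\ge1}\delta_r,\qquad\delta_r(I^j)\subset I^{j-r}.
\]
Up to normalization, these are Deligne's invariants of the real mixed Hodge structure. By uniqueness they commute with morphisms of Hodge--Tate structures.

\begin{lemma}\label{lm:commute}
If $U$ is a subquotient of a structure of Gamma type, then the operators $\delta_r$ commute with each other.
\end{lemma}

\begin{proof}
We may assume that $U$ is of Gamma type. Let $\bar c$ be the conjugate of $c$ with respect to $R$. The conjugate of $I^j=A^j_\bC$ with respect to $e^cA$ is $e^{c-\bar c}I^j$. Thus $\log\tau_U=c-\bar c$, and its homogeneous components lie in $R\otimes\bC$.
\end{proof}

Put $C:=\bP^1\setminus\{0,1,\infty\}$. We use the following results.

\begin{enumerate}
\item[(M1)] (\cite[Sections 1--2]{DG}.) In the description of $\MT(\bZ)$ by $\cU$-modules, the $\sigma_r$ act as derivations on tensor products. The Hodge realization is fully faithful, and its image is closed under subobjects. The realization of a module $A$ is $A_\bC$ with the split filtrations and the rational structure $e^cA$, where $c$ is a Lie series in the $\sigma_r$ with complex coefficients.

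\item[(M2)] (\cite[Sections 3--5]{DG}.) Let $\mathcal P_m$ be the variation of mixed Hodge structure on $C\times C$ whose fiber at $(a,b)$ is dual to the space of paths $\bQ[\pi_1(C;a,b)]$ modulo the $(m+1)$-st power of the augmentation ideal. For $a\ne b$, Beilinson's theorem identifies this fiber with
\[
H^m\bigl(C^m,\{a=z_1\}\cup\{z_1=z_2\}\cup\dots\cup\{z_m=b\}\bigr),
\]
and the other cohomology groups of this pair vanish. The limit of $\mathcal P_m$ at $(0,1)$ and its two logarithms of monodromy come from $\MT(\bZ)$.

Let $\Pi_m$ be the common kernel of these two operators. For $j\le m$, the space $I^j(\Pi_m)$ has a basis of those words $\kappa$ of length $j$ in $dx/x$ and $dx/(1-x)$ whose iterated integral from $0$ to $1$ converges. The class of $(2\pi i)^{-j}\kappa$ in $\Gr^W_{2j}$ is rational. The straight path is a rational linear form on $\Pi_m$, and its value on $\kappa$ is the corresponding multiple zeta value.

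\item[(M3)] (Brown \cite{Bro}.) Let $\varepsilon\in I^0(\Pi_m^\vee)$ be dual to the empty word. For $j\le m$, the linear forms $u\mapsto(u\varepsilon)(\kappa)$ with $\kappa\in\Gr^W_{2j}\Pi_m$ span the dual of $\cU^{-j}$. This is the statement that motivic multiple zeta values, taken modulo $\zeta(2)$, span the coordinate ring of the unipotent Galois group of $\MT(\bZ)$.
\end{enumerate}

By (M1), if $v\in I^j$ lies in the realization of a motive and has rational class $\bar v$ in $\Gr^W_{2j}$, then $\gen v$ is the realization of $\cU\bar v$. Hence (M3) says that
\begin{equation}\label{eq:brown}
\gen\varepsilon\cong\mathbf M_m .
\end{equation}

\section{Construction of Calabi--Yau pencils}\label{sc:construction}

Let $S$ be a smooth projective variety of dimension $w$ over $\bQ$, and let $g\ne0$ be a rational function on $S$. We denote by $B$ and $E$ the reduced divisors of zeros and poles of $g$, and put $\Delta:=B+E$ and $X:=S\setminus\Delta$.

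\begin{definition}
The pair $(S,g)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\Delta$ is a sum of smooth divisors over $\bQ$ which meet transversally, and $g$ has constant order along each of them. We call them the components of $\Delta$, without requiring them to be connected.
\item[(A2)] There is a top form $\omega$ on $S$ with divisor $-B$.
\item[(A3)] $H^1(S,T_S(-\log\Delta))=0$.
\item[(A4)] $S$ is simply connected, and all strata have $h^{p,q}=0$ for $p\ne q$. Here the strata are $S$ and the intersections of components of $\Delta$.
\end{enumerate}
\end{definition}

\subsection{Reduction to simple zeros}

A multiple zero of $g$ can be replaced by simple zeros at the cost of raising the dimension.

\begin{lemma}\label{lm:dwork}
Let $(S,g)$ be admissible and $p\ge2$. Let $B_0$ be either a component of $B$ along which $g$ has order $p$, or the empty set. There is an admissible pair $(S',g')$ with a $\bP^{p-1}$-bundle $\pi\colon S'\to S$, trivialized over $S\setminus B_0$ by functions $\xi_1,\dots,\xi_p$ with $\sum\xi_l=1$, such that
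\[
g'=g\,\xi_1\cdots\xi_p,\qquad \omega'=\omega\wedge\frac{d\xi_1\wedge\dots\wedge d\xi_{p-1}}{\xi_1\cdots\xi_p}.
\]
The zeros of $g'$ are $p$ components of order one and the preimages of the components of $B-B_0$, with unchanged orders.
\end{lemma}

\begin{proof}
Let $b$ be the canonical section of $\cO(B_0)$, and let $\pi\colon\widehat S\to S$ be the projective completion of the vector bundle $\cO(B_0)^{\oplus p}$. It has homogeneous coordinates $y_1,\dots,y_p\in H^0(\cO(1))$ and $h\in H^0(\cO(1)\otimes\pi^*\cO(-B_0))$. We set
\[
S':=\{y_1+\dots+y_p=bh\},\qquad \xi_l:=y_l/(bh).
\]
Then
\[
\operatorname{div}g'=\pi^*(\operatorname{div}g-pB_0)+\sum_l\{y_l=0\}-p\{h=0\}.
\]
Thus $\Delta'$ is the restriction of $\widehat\Delta:=\pi^{-1}(\Delta-B_0)+\sum_l\{y_l=0\}+\{h=0\}$.

Where some $y_l$ is nonzero, we eliminate it, and the other $y$'s and $h$ are homogeneous coordinates on the fibers of $S'$. Where all $y_l$ vanish, we have $h\ne0$ and $b=0$, and we can replace the local coordinate $b$ by $y_p$. Hence $S'$ is transversal to $\widehat\Delta$, which gives (A1). In the chart $h=1$ we have
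\[
\omega'=b\,\omega\wedge\frac{dy_1\wedge\dots\wedge dy_{p-1}}{y_1\cdots y_p}.
\]
This form has order zero along $h=0$, so (A2) holds. Every stratum of $S'$ is a projective bundle over a stratum of $S$, which gives (A4).

For (A3), consider the sequence
\[
0\to T_{S'}(-\log\Delta')\to T_{\widehat S}(-\log\widehat\Delta)|_{S'}\to\cO_{S'}(1)\to0 .
\]
The middle term is an extension of $\pi^*T_S(-\log(\Delta-B_0))$ by the trivial bundle with basis $y_l\partial/\partial y_l$. The last two terms have no higher direct images, and
\[
\pi_*\cO_{S'}(1)=\Bigl(\bigoplus_l\cO\,y_l\oplus\cO(B_0)h\Bigr)\Big/\cO\cdot\Bigl(\sum_l y_l-bh\Bigr).
\]
The fields $y_l\partial/\partial y_l$ map to the $y_l$. These span a free subsheaf of rank $p$, with quotient $\cO(B_0)|_{B_0}$. Therefore $R\pi_*T_{S'}(-\log\Delta')$ is represented, up to sign, by the natural map
\[
T_S(-\log(\Delta-B_0))\to\cO(B_0)|_{B_0}.
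\]
This map is surjective with kernel $T_S(-\log\Delta)$, and (A3) follows.
\end{proof}

We apply Lemma \ref{lm:dwork} to every component of $B$ of order at least two, and any number of times with $B_0=\emptyset$. The resulting admissible pair $(S',g')$ has only simple zeros. The variety $S'$ is a fiber product of projective bundles over $S$, so its fiber $\Phi$ is a product of projective spaces. The dimension
\[
k:=\dim\Phi
\]
can be given any sufficiently large value. We assume $k\ge4$ and put $n:=w+k-1$.

\subsection{Resolution of the pencil}

We remove the base locus of $g'$ by a procedure familiar from compactifications of Landau--Ginzburg models (cf.\ \cite{Prz}). Blow up the intersection of a zero component and a pole component of order $\mu$. Along the exceptional divisor, $g'$ has order $1-\mu$ and $\omega'$ has order zero. The center is a stratum. Hence the total transform of $\Delta'$ has normal crossings, the logarithmic tangent bundle is the pullback of the previous one, and the new strata still satisfy (A4).

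Among the pole components meeting the zero divisor, choose one of maximal order. Blow up in turn its intersections with all zero components. It becomes disjoint from the zero divisor, and the new pole components have smaller order. After finitely many such steps, $g'$ becomes a morphism $t\colon Z\to\bP^1$.

\begin{proposition}\label{pr:pencil}
Any sequence of such blow-ups which resolves $g'$ gives a maximal Calabi--Yau pencil of dimension $n$.
\end{proposition}

\begin{proof}
The fiber $Y_0$ is the strict transform of $B'$, and $\operatorname{div}\omega'=-Y_0$ on $Z$. This is condition (1) of Definition \ref{df:pencil}. The strata of $Y_0$ have only classes of type $(p,p)$. By Steenbrink's spectral sequence \cite{Ste}, the limit mixed Hodge structures in all degrees are Hodge--Tate. This gives (3).

Let $Y$ be a general fiber. The sequence $0\to K_Z\to\cO_Z\to\cO_Y\to0$ shows that $Y$ is connected and that $H^p(\cO_Y)=0$ for $0<p<n$. Let $\overline Y\subset S'$ be the corresponding anticanonical divisor. Each fiber of $\overline Y\to S$ is $\Phi$ or an ample divisor in $\Phi$. It is connected and simply connected by the Lefschetz theorem. Each blow-up induces on the member of the pencil a map whose fibers are points or projective lines. A proper surjection of varieties with connected and simply connected fibers induces an isomorphism of fundamental groups \cite{Sma}. Hence $\pi_1(Y)=\pi_1(S)=1$.

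It remains to compute $h^1(T_Y)=h^{n-1,1}(Y)=\dim\Gr^W_{2n-2}H$. This number is at least one, since $N$ is injective on the line $\Gr^W_{2n}H$. For the upper bound, let $\Delta_Z$ be the reduced total transform of $\Delta'$, and put $\mathcal T:=T_Z(-\log\Delta_Z)$. By (A3) we have $H^1(\mathcal T)=0$. By Serre duality,
\[
H^2(Z,\mathcal T(-Y))\cong H^{n-1}(Z,\Omega^1_Z(\log\Delta_Z))^\vee .
\]
This vanishes by the residue sequence and (A4), because $n-1\ge2$. Hence $H^1(\mathcal T|_Y)=0$. Put $D:=\Delta_Z\cap Y$. The sequence
\[
0\to T_Y(-\log D)\to\mathcal T|_Y\to\cO_Y\to0
\]
now gives $h^1(T_Y(-\log D))\le1$.

A component of $\Delta_Z$ which meets $Y$ comes from a blow-up with $\mu=1$. It is birational to a $\bP^1$-bundle over the center, and $t$ has degree one on the general fiber of this bundle. Thus the corresponding component $D_i$ of $D$ is birational to the center. Since $K_Y=0$ and $n\ge3$, we obtain
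\[
H^1(N_{D_i/Y})=H^1(K_{D_i})=H^{n-2}(\cO_{D_i})^\vee=0.
\]
Therefore $H^1(T_Y(-\log D))\to H^1(T_Y)$ is surjective, and $h^1(T_Y)=1$.
\end{proof}

\section{The limit of the volume form}\label{sc:limit}

We keep the notation of Section \ref{sc:construction}, and write $\pi\colon Z\to S$ for the projection. Over $X$, every center of a blow-up is a product with $X$. Hence
\begin{equation}\label{eq:product}
\pi^{-1}(X)=X\times Z_\Phi,\qquad t=g\cdot t_\Phi,
\end{equation}
where $t_\Phi\colon Z_\Phi\to\bP^1$ is a pencil obtained by the same construction with $S$ replaced by a point. Let $V$ be its limit mixed Hodge structure in degree $k-1$. It is Hodge--Tate with weights between $0$ and $2k-2$. Let $v$ span $F^{k-1}V_\bC$. Then $N^{k-1}v\ne0$.

Let $U$ be any Hodge--Tate structure with a morphism $N\colon U\to U(-1)$, and put
\[
s:=-N/2\pi i .
\]
We define an admissible variation of mixed Hodge structure $U_g$ on $X$. Its vector bundle is $U_\bC\otimes\cO_X$ with constant filtrations, its connection is $d+s\,d\log g$, and its rational local system is $g^{-s}U$.

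The projection $q\colon V\to\Gr^W_{2k-2}V\cong\bQ(1-k)$ induces a map
\begin{equation}\label{eq:top}
F^nH^w(X,V_g)\to F^wH^w(X)=H^0(S,\Omega^w_S(\log\Delta)).
\end{equation}
It is injective, since $F^nH^w(X,(\ker q)_g)=0$. For a logarithmic top form $\alpha$, the class $\alpha\otimes v$ lies in $F^n$ and maps to $q(v)\alpha$. Thus $F^nH^w(X,V_g)$ consists exactly of these classes.

\begin{lemma}\label{lm:restriction}
There is a morphism of mixed Hodge structures $r\colon H\to H^w(X,V_g)$ such that $r(\Omega)$ is a nonzero multiple of $\omega\otimes v$.
\end{lemma}

\begin{proof}
We use mixed Hodge modules \cite{Sai}. Let $\Psi$ be the complex on $S$ of nearby cycles of $R(\pi,t)_*\bQ_Z$ along $t=0$. Nearby cycles commute with proper direct images, so $H=H^n(S,\Psi)$. By the decomposition theorem and the exactness of nearby cycles, $\Psi$ is the direct sum of its shifted cohomology objects.

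Let $V^j$ be the limit mixed Hodge structure of $t_\Phi$ in degree $j$. Replacing the coordinate $t_\Phi$ by $g(x)t_\Phi$ transforms the limit Hodge filtration by $g(x)^s$. Hence \eqref{eq:product} gives
\[
\Psi|_X\cong\bigoplus_jV^j_g[-j].
\]
We define $r$ as the restriction to $X$, followed by the projection to the summand $j=k-1$. The largest Hodge index occurring in $H^{n-j}(X,V^j_g)$ is at most
\[
\min(n-j,w)+\min(j,k-1),
\]
which is less than $n$ unless $j=k-1$. So the restriction of $\Omega$ lies in that summand, and equals $\alpha\otimes v$ for some logarithmic form $\alpha$.

To find $\alpha$, take a point of $\Phi$ where all but one of the $\xi_l$ of each factor vanish. Near it there are coordinates $z_1,\dots,z_k$ with $t_\Phi=z_1\cdots z_k$ and
\[
\omega'=\pm(1+O(z))\,\omega\wedge d\log z_1\wedge\dots\wedge d\log z_k.
\]
For a compact $w$-cycle $\gamma$ in $X$, a small fixed $\epsilon_0$, and $t$ near zero, consider the cycle
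\[
\{(x,z)\mid x\in\gamma,\ |z_1|=\dots=|z_{k-1}|=\epsilon_0,\ g(x)z_1\cdots z_k=t\}\subset Y_t.
\]
It is invariant under monodromy, and the period of $\omega'/d\log t$ over it tends to $\pm(2\pi i)^{k-1}\int_\gamma\omega$. On the other hand, the value of $\alpha\otimes v$ on this cycle is $\int_\gamma\alpha$ times the value of $v$ on the torus. The latter is nonzero, by the same computation with $S$ a point. Hence $\alpha$ is a nonzero multiple of $\omega$.
\end{proof}

Put $L:=H^w(S\setminus B,E\setminus B)$. Its Hodge filtration is computed by $\Omega^\bullet_S(\log\Delta)(-E)$, so $F^wL_\bC=H^0(K_S+B)=\bC\omega$.

\begin{proposition}\label{pr:quotient}
Suppose that $k>w$, and that $H^i(S\setminus B,E\setminus B)=0$ for $i\ne w$. Then there is a surjection $\gen\Omega\to\gen\omega(1-k)$, where $\gen\omega\subset L$.
\end{proposition}

\begin{proof}
Let $j\colon X\to S\setminus B$ be the inclusion, and put $L(U):=H^w(S\setminus B,j_!U_g)$. The weight-graded pieces of $U_g$ are constant. By the hypothesis, $j_!U_g$ has cohomology only in degree $w$. Hence the functor $(U,N)\mapsto L(U)$ is exact. Consider the natural maps
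\[
H^w(X,V_g)\xleftarrow{\ \varphi\ }L(V)\xrightarrow{\ L(q)\ }L(1-k).
\]
The operator $N^{k-1}$ on $V$ is $q$ followed by an injection. By exactness, $L(q)$ is surjective, and its kernel is the kernel of $N^{k-1}$ on $L(V)$.

The kernel of $\varphi$ is a quotient of $H^{w-1}(E\setminus B,Rj_*V_g)$. At a point of $E\setminus B$, the stalk of $R^ij_*V_g$ is a cohomology group of the local fundamental group with coefficients in $V$. A loop around a pole component of order $\mu>0$ acts on $V$ by $e^{\pm\mu N}$, and it acts trivially on this cohomology. Since $e^{\pm\mu N}-1$ is $N$ times an invertible series in $N$, the operator $N$ kills every $R^ij_*V_g|_{E\setminus B}$. The hypercohomology spectral sequence shows that $N^w$ kills $\ker\varphi$.

As $k-1\ge w$, we conclude that $\ker\varphi\subset\ker L(q)$. Thus $L(q)$ factors through the image of $\varphi$. By strictness, $\omega$ lifts to an element $\Omega'\in F^nL(V)$. By Lemma \ref{lm:restriction} and the injectivity of \eqref{eq:top}, $\varphi(\Omega')$ is a nonzero multiple of $r(\Omega)$. Hence $r(\gen\Omega)=\gen{\varphi(\Omega')}$ lies in the image of $\varphi$, and it maps onto $\gen\omega(1-k)$.
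\end{proof}

\section{Proof of Theorem \ref{th:main1}}\label{sc:proof1}

\subsection{The pentagon}

Let $S=\overline M_{0,5}$ be the blow-up of $\bP^1\times\bP^1$ at $(1,1)$, $(0,\infty)$ and $(\infty,0)$. The functions
\[
(u_1,\dots,u_5)=\Bigl(x,\ 1-xy,\ y,\ \frac{1-y}{1-xy},\ \frac{1-x}{1-xy}\Bigr)
\]
identify $X=M_{0,5}$ with the subvariety of $\mathbb G_m^5$ defined by $u_l+u_{l-1}u_{l+1}=1$ for $l\in\bZ/5$. We set
\[
g:=u_1\cdots u_5=\frac{x(1-x)y(1-y)}{1-xy},\qquad\omega:=\frac{dx\wedge dy}{x(1-x)y(1-y)},\qquad\eta:=g\omega .
\]
The function $g$ has simple zeros along the five boundary lines which are the poles of $\omega$, and simple poles along the other five. The surface $S$ is a del Pezzo surface of degree five, so $H^1(T_S)=0$. The ten lines have normal bundle $\cO(-1)$, and (A3) follows. Thus $(S,g)$ is admissible.

We apply Lemma \ref{lm:dwork} once, with $B_0=\emptyset$ and $p=n$. Proposition \ref{pr:pencil} gives a maximal Calabi--Yau pencil birational to \eqref{eq:example}. Here $k=n-1\geq9$, so $s^8v\ne0$.

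The group $\bZ/5$ permutes the $u_l$ cyclically, and preserves $g$, $\omega$ and $\eta$. We put
\[
\Lambda:=H^2(X,V_g)^{\bZ/5}.
\]
Since $X$ is the complement of a line arrangement, the sheaves $\Omega^p_S(\log\Delta)$ have no higher cohomology. Hence $H^*(X,V_g)_\bC$ is computed by global logarithmic forms with values in $V_\bC$, with differential $s\,d\log g\wedge$. The spaces of logarithmic forms have dimensions $1$, $5$ and $6$.

The forms $d\log u_l$ are a basis in degree one, so the invariant $1$-forms are the multiples of $d\log g$. A nontrivial rotation has two fixed points, at which all $u_l$ equal a root of $u^2+u=1$. By the Lefschetz formula its trace on $H^2(X)$ is $1$. Thus the invariant $2$-forms have dimension $(6+4)/5=2$, and are spanned by $\omega$ and $\eta$. We obtain
\[
\Lambda_\bC=(\omega\otimes V_\bC)\oplus(\eta\otimes V_\bC)=V_\bC^{\oplus2}.
\]
The structure $\Lambda$ is Hodge--Tate. Classes with values in $I^j(V)$ lie in $F^{j+2}\cap W_{2j+4}$, so $I^{j+2}(\Lambda)=I^j(V)^{\oplus2}$.

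\subsection{The rational structure}

Let $\Theta:=\{0<x,y<1\}$. Its closure in $S$ is a pentagon with sides on $B$. For the moment we regard $s$ as a complex variable, and define by analytic continuation
\[
a(s):=\frac{s^2}5\int_\Theta g^s\omega,\qquad b(s):=\frac{s^2}5\int_\Theta g^s\eta .
\]

\begin{lemma}\label{lm:expansion}
The functions $a$ and $b$ are holomorphic at zero and have real Taylor coefficients. With $\zeta_j:=\zeta(j)$,
\begin{align*}
a(s)&=1-\tfrac75\zeta_2s^2+2\zeta_3s^3+a_4s^4+(\zeta_5-3\zeta_2\zeta_3)s^5+O(s^6),\\
b(s)&=\tfrac15\zeta_2s^2-\zeta_3s^3+b_4s^4+(\zeta_2\zeta_3-\tfrac{11}2\zeta_5)s^5+O(s^6)
\end{align*}
for some real numbers $a_4,b_4$.
\end{lemma}

\begin{proof}
Put $G:=\Gamma(1+s)^4/\Gamma(1+2s)^2$ and $\lambda(z):=(1+z)^3/(1+2z)^2$, so that
\begin{align*}
G&=1-2\zeta_2s^2+4\zeta_3s^3-2\zeta_4s^4+(12\zeta_5-8\zeta_2\zeta_3)s^5+O(s^6),\\
\lambda(z)&=1-z+3z^2-7z^3+O(z^4).
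\end{align*}
For $e=0,1$, the series
\[
\Sigma_e:=\sum_{l\ge1}\frac1{l^e(l+2s)^2}\prod_{j=1}^{l-1}\lambda(s/j)
\]
converges uniformly near $s=0$. Expanding the power of $1-xy$ by the binomial series and using the beta integral, we find
\[
\int_\Theta g^s\eta=G\,\Sigma_0,\qquad s^2\int_\Theta g^s\,\frac{dx\wedge dy}{xy}=G\,(1+s^3\Sigma_1).
\]
We have $dx\wedge dy/(xy)=(1-u_1)(1-u_3)\,\omega$, and direct substitution gives
\[
\sum_{l\in\bZ/5}(1-u_l)(1-u_{l+2})=1-3g.
\]
The five summands have the same integral against $g^s\omega$ over $\Theta$. Hence
\begin{equation}\label{eq:ab}
b=\tfrac15s^2G\,\Sigma_0,\qquad a=G\,(1+s^3\Sigma_1)+3b.
\end{equation}
Termwise expansion gives
\begin{align*}
\Sigma_0={}&\zeta_2-\bigl(4\zeta_3+\zeta(2,1)\bigr)s+(*)s^2-\bigl(32\zeta_5+12\zeta(4,1)+12\zeta(3,2)+4\zeta(3,1,1)\\
&\qquad+7\zeta(2,3)+3\zeta(2,2,1)+3\zeta(2,1,2)+\zeta(2,1,1,1)\bigr)s^3+O(s^4),\\
\Sigma_1={}&\zeta_3+(*)s+\bigl(12\zeta_5+4\zeta(4,1)+3\zeta(3,2)+\zeta(3,1,1)\bigr)s^2+O(s^3).
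\end{align*}
Modulo $s^6$, the coefficients $(*)$ affect only $a_4$ and $b_4$. We use the classical evaluations $\zeta(2,1)=\zeta_3$, $\zeta(2,1,1,1)=\zeta_5$ and
\begin{align*}
\zeta(4,1)=\zeta(3,1,1)&=2\zeta_5-\zeta_2\zeta_3,\\
\zeta(3,2)=\zeta(2,2,1)&=3\zeta_2\zeta_3-\tfrac{11}2\zeta_5,\\
\zeta(2,3)=\zeta(2,1,2)&=\tfrac92\zeta_5-2\zeta_2\zeta_3.
\end{align*}
The coefficients of $s$ and $s^3$ in $\Sigma_0$ become $-5\zeta_3$ and $-\frac{55}2\zeta_5-9\zeta_2\zeta_3$. The coefficient of $s^2$ in $\Sigma_1$ becomes $\frac{11}2\zeta_5+4\zeta_2\zeta_3$. Substitution in \eqref{eq:ab} proves the lemma.
\end{proof}

The series $a(s)$ starts with the Frobenius constants of Ap\'ery's operator for $\zeta(2)$ listed in \cite{BV}. We set
\[
P(s):=\begin{pmatrix}a(s)&b(s)\\-b(-s)&a(-s)\end{pmatrix},
\]
so that $P(0)$ is the identity.

\begin{lemma}\label{lm:rational}
The rational structure of $\Lambda$ is $(2\pi i)^{-2}P(s)^{-1}V^{\oplus2}$, where $s=-N/2\pi i$.
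\end{lemma}

\begin{proof}
The functions $u_l':=u_l/(u_l-1)$ satisfy $u_l'+u'_{l-2}u'_{l+2}=1$ and $\prod_lu'_l=-1/g$. Hence $\iota^*u_l=u'_{2l}$ defines an automorphism $\iota$ of $X$ with $\iota^*g=-1/g$. It extends to $S$ and exchanges $B$ and $E$. The forms $\omega$ and $\eta$ have double residues $\pm1$ at the nodes of their polar divisors. Therefore $\iota^*\omega=\pm\eta$ and $\iota^*\eta=\mp\omega$. For a suitable orientation and branch of $g^s$, it follows that
\[
\frac{s^2}5\int_{\iota(\Theta)}g^s\omega=-e^{\pi is}b(-s),\qquad\frac{s^2}5\int_{\iota(\Theta)}g^s\eta=e^{\pi is}a(-s).
\]

The function $g$ has order $\pm1$ along each side of $\Theta$ and $\iota(\Theta)$, and two sides meet at each corner. By the usual regularization \cite[Chapter 3]{AK}, the products of these two chains with $(e^{2\pi is}-1)^2$ are represented by compact twisted cycles with coefficients in $\bZ[e^{\pm2\pi is}]$. Their periods are $(e^{2\pi is}-1)^2$ times the analytically continued integrals.

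Now substitute $s=-N/2\pi i$. Then $e^{2\pi is}=e^{-N}$ is rational, so integration over the two cycles is a $\bQ$-linear map $\Lambda\to V^{\oplus2}$. The operators $e^{\pi is}$ and $(e^{2\pi is}-1)/(2\pi is)$ are rational automorphisms of $V$. Removing these factors, we see that $(2\pi i)^2P(s)$ maps $\Lambda$ into $V^{\oplus2}$. It is invertible over $\bC$, and the lemma follows.
\end{proof}

\subsection{The commutator}

Let $c_V$ and $c_\Lambda$ be the complex conjugations of $V_\bC$ and $\Lambda_\bC$. Since $N$ is real, $c_Vs=-sc_V$. By Lemma \ref{lm:rational},
\[
c_\Lambda=P(s)^{-1}c_VP(s)=Q(s)c_V,\qquad Q(s):=P(s)^{-1}P(-s).
\]
It follows that $\tau_\Lambda=Q(s)\tau_V$. The two factors commute, since $\tau_V$ commutes with the morphism $N$. If we write $\log Q(s)=\sum_rQ_rs^r$, then
\begin{equation}\label{eq:delta}
\delta_r^\Lambda=Q_rs^r+\delta_r^V .
\end{equation}
Write $P(s)=\sum_rP_rs^r$. Since $P_0=1$ and $P_1=0$, we have
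\[
Q(s)=1-2P_3s^3-2(P_5-P_2P_3)s^5+O(s^6).
\]
By Lemma \ref{lm:expansion},
\[
P_2=\frac{\zeta_2}5\begin{pmatrix}-7&1\\-1&-7\end{pmatrix},\qquad
P_3=\zeta_3\begin{pmatrix}2&-1\\-1&-2\end{pmatrix},\qquad
P_5-P_2P_3=\frac{\zeta_5}2\begin{pmatrix}2&-11\\-11&-2\end{pmatrix}.
\]
Hence
\[
[Q_3,Q_5]=80\,\zeta_3\zeta_5\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The operators $\delta_r^V$ act diagonally and commute with $s$. By \eqref{eq:delta}, the $\eta$-component of $[\delta^\Lambda_3,\delta^\Lambda_5](\omega\otimes v)$ is therefore
\[
80\,\zeta(3)\zeta(5)\,s^8v\ne0 .
\]
By Lemma \ref{lm:restriction}, $\gen{\omega\otimes v}$ is a quotient of $\gen\Omega$. Thus $\delta_3$ and $\delta_5$ do not commute on $\gen\Omega$, and Theorem \ref{th:main1} follows from Lemma \ref{lm:commute}. \qed

\section{Proof of Theorem \ref{th:main2}}\label{sc:proof2}

\subsection{Chains of points on a line}

Put $w:=m+2$ and $\mathbf P:=(\bP^1)^w$, with coordinates $x_1,\dots,x_w$. For $1\le l<w$, $1\le i\le j\le w$ and $a\in\{0,1,\infty\}$, we set
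\[
G_l:=\{x_l=x_{l+1}\},\qquad C^a_{ij}:=\{x_i=\dots=x_j=a\}.
\]
The complement of the divisors $G_l$ and $C^a_{ii}$ is $X=C^w\setminus\bigcup_lG_l$.

Near any point, this arrangement is a product indexed by the maximal runs of equal consecutive coordinates. A run with value in $C$ contributes a normal crossing divisor. A run with value $0$, $1$ or $\infty$ contributes the graphic arrangement of the cone over a path. The $2$-connected induced subgraphs of this cone are the cones over subpaths. Hence the irreducible flats of the arrangement are the $G_l$ and the $C^a_{ij}$.

Let $\beta\colon S\to\mathbf P$ be the minimal wonderful model \cite{DP,Li}. It is obtained by blowing up the $C^a_{ij}$ with $i<j$ in order of increasing dimension. We recall its standard properties.
\begin{itemize}
\item The boundary $\Delta=S\setminus X$ has simple normal crossings. It has one component for each irreducible flat, which we denote by the same symbol. The order of a function along a component is its multiplicity along the flat.
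\item The local coordinates in the standard charts are Laurent monomials in $x_l$, $1-x_l$ and $x_{l+1}-x_l$. In particular, the logarithmic differentials of these functions generate $\Omega^1_S(\log\Delta)$.
\item The open strata are products of complements of hyperplane arrangements.
\end{itemize}

With $d_l:=3^{l-1}$, we define
\[
g:=x_1\prod_{l=1}^w(1-x_l)^{d_l}\prod_{l=1}^{w-1}\Bigl(\frac{x_{l+1}-x_l}{x_{l+1}(1-x_l)}\Bigr)^{2d_l},\qquad
\omega:=\frac{dx_1\wedge\dots\wedge dx_w}{x_1(x_2-x_1)\cdots(x_w-x_{w-1})(1-x_w)}.
\]

\begin{lemma}\label{lm:chain}
The pair $(S,g)$ is admissible, with $B=\sum_lG_l+\sum_jC^0_{1j}+\sum_iC^1_{iw}$ and $E=\Delta-B$.
\end{lemma}

\begin{proof}
The order of $g$ along $G_l$, $C^0_{1j}$ and $C^1_{iw}$ is $2d_l$, $1$ and $d_i+\dots+d_w$ respectively. Along the other components we have
\begin{align*}
\operatorname{ord}_{C^0_{ij}}g&=-2d_{i-1}&&(i>1),\\
\operatorname{ord}_{C^1_{ij}}g&=d_i+\dots+d_j-2d_j&&(j<w),\\
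\operatorname{ord}_{C^\infty_{ij}}g&\le-(d_i+\dots+d_j)+2(d_i+\dots+d_{j-1}).
\end{align*}
All three are negative, because $d_j>d_1+\dots+d_{j-1}$. This identifies $B$ and $E$, and gives (A1).

On $\mathbf P$, the form $\omega$ has no zeros, and has simple poles along the $G_l$, $C^0_{11}$ and $C^1_{ww}$. The flat $C^a_{ij}$ has codimension $j-i+1$ and lies in exactly $j-i$ of the $G_l$. Hence $\omega$ has order $-1$ along $C^0_{1j}$ and $C^1_{iw}$, and order zero along the other $C^a_{ij}$. This is (A2).

The variety $S$ is rational, hence simply connected. The Hodge--Deligne polynomials of the open strata are polynomials in the product of the two variables. The same then holds for the closed strata, which are smooth and projective. This gives (A4).

For (A3), write $M:=\overline M_{0,5}$ as the blow-up of $\bP^1\times\bP^1$ at the three points $(a,a)$. The pair $(x_l,x_{l+1})$ defines a morphism $\rho_l\colon S\to M$. It factors through a birational morphism $S\to M\times(\bP^1)^{w-2}$, so $R\rho_{l*}\cO_S=\cO_M$. Consider the complex
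\[
0\to\bigoplus_{l=2}^{w-1}x_l^*\Omega^1_{\bP^1}(\log\{0,1,\infty\})\to\bigoplus_{l=1}^{w-1}\rho_l^*\Omega^1_M(\log\partial M)\to\Omega^1_S(\log\Delta)\to0,
\]
where the first map is the difference of the pullbacks through $\rho_{l-1}$ and $\rho_l$. The two projections $M\to\bP^1$ are log smooth, and the first map has triangular form. Hence it is injective on fibers. The second map is surjective by the description of the charts. The ranks are $w-2$, $2w-2$ and $w$, so the complex is exact.

We take the dual sequence. We have $H^0(S,x_l^*\cO(-1))=0$. Also $H^1(S,\rho_l^*T_M(-\log\partial M))=0$, since $M$ satisfies (A3) by Section \ref{sc:proof1}. Therefore $H^1(T_S(-\log\Delta))=0$.
\end{proof}

\subsection{Relative cohomology}

\begin{lemma}\label{lm:paths}
The group $M^i:=H^i(S\setminus E,B\setminus E)$ vanishes for $i\ne w$. There is an injection of mixed Hodge structures $\Pi_m\to M^w$.
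\end{lemma}

\begin{proof}
Let $\cK$ be the extension by zero of $\bQ_X$ to $C^w$, and let $\overline\cK$ be its derived direct image on $\mathbf P$. Put $D_0:=\{x_1=0\}$ and $D_1:=\{x_w=1\}$ in $\mathbf P$. In this proof, cohomology of closed subsets of $\mathbf P$ has coefficients in $\overline\cK$.

The groups $M^i$ are the cohomology of $\bQ_X$, extended by zero along $B$ and by derived direct image along $E$. Since $\Delta$ has normal crossings, the components can be treated in any order. The set $\beta^{-1}(D_0\cup D_1)$ is the union of the $C^0_{1j}$ and $C^1_{iw}$, and $\beta^{-1}(\mathbf P\setminus C^w)$ is the union of this set with $E$. Hence
\[
M^i=H^i(\mathbf P,D_0\cup D_1).
\]

All the $C^\infty_{ij}$ belong to $E$. Treating them last, we see that $M^i$ is the cohomology of a complex on $\mathbb A^w$. This complex is obtained from $\bQ_X$ by extensions by zero and direct images along affine open embeddings, so its shift by $w$ is perverse. By Artin vanishing, $M^i=0$ for $i>w$.

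For $a\in C$, the cohomology of the pair
\[
\bigl(C^l,\{a=z_1\}\cup\{z_1=z_2\}\cup\dots\cup\{z_{l-1}=z_l\}\bigr)
\]
is concentrated in degree $l$. Indeed, compactly supported isotopies of $C$ act diagonally and preserve the diagonals. They trivialize the projection to $z_1$ locally. The assertion then follows by induction, since $(C,\{a\})$ has cohomology only in degree one with coefficients in any local system.

Consequently $Rx_{1*}\cK$ is a local system on $C$ placed in degree $w-1$. By symmetry, so is $Rx_{w*}\cK$. The groups $H^*(\mathbf P,D_0)$ are the cohomology of the first of these complexes relative to a punctured disc at $0$. The groups $H^*(D_1)$ are the cohomology of the second on a punctured disc at $1$. Therefore
\begin{equation}\label{eq:vanish}
H^i(\mathbf P,D_0)=0\quad(i<w),\qquad H^i(D_1)=0\quad(i<w-1).
\end{equation}
In the same way, the projection $(x_1,x_w)$ is locally trivial away from the diagonal of $C\times C$. There the direct image of $\cK$ is $\mathcal P_m[-m]$, by (M2). Taking cohomology on a product of punctured discs at $(0,1)$, we get
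\begin{equation}\label{eq:corner}
H^i(D_0\cap D_1)=0\quad(i<w-2),\qquad H^{w-2}(D_0\cap D_1)=\Pi_m .
\end{equation}

By \eqref{eq:vanish}, \eqref{eq:corner} and the exact sequence of a pair, $H^i(D_1,D_0\cap D_1)$ vanishes for $i<w-1$, and contains $\Pi_m$ for $i=w-1$. The exact sequence
\[
H^{i-1}(\mathbf P,D_0)\to H^{i-1}(D_1,D_0\cap D_1)\to M^i\to H^i(\mathbf P,D_0)
\]
then shows that $M^i=0$ for $i<w$, and that $\Pi_m$ injects into $M^w$. All these constructions take place in mixed Hodge modules, so the injection is a morphism of mixed Hodge structures.
\end{proof}

We now prove Theorem \ref{th:main2}. By Lemma \ref{lm:chain} and Proposition \ref{pr:pencil}, the pair $(S,g)$ gives a maximal Calabi--Yau pencil of dimension $n=w+k-1$ for every sufficiently large $k$. We take $k>w$. Poincar\'e duality gives
\[
H^i(S\setminus B,E\setminus B)\cong(M^{2w-i})^\vee(-w).
\]
By Lemma \ref{lm:paths}, the hypothesis of Proposition \ref{pr:quotient} holds, and $L$ surjects onto $\Pi_m^\vee(-w)$. By strictness, this surjection maps $F^wL_\bC=\bC\omega$ onto $\bC\varepsilon$. Using \eqref{eq:brown}, we obtain surjections
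\[
\gen\Omega\to\gen\omega(1-k)\to\gen\varepsilon(1-k-w)\cong\mathbf M_m(-n).
\]
This proves Theorem \ref{th:main2}. \qed

\section{Example}\label{sc:example}

We compute one period of the family \eqref{eq:example}, for comparison with \eqref{eq:gamma}. In this section $\Omega_t=\omega'/d\log t$, without rescaling. For small $t>0$, the points of \eqref{eq:example} with $0<x,y<1$ and all $\xi_l>0$ form a compact cycle $C_t$. By Fubini's theorem and the Dirichlet integral, with a suitable orientation,
\[
\int_0^\infty t^s\Bigl(\int_{C_t}\Omega_t\Bigr)\frac{dt}t=\frac{5a(s)}{s^2}\cdot\frac{\Gamma(s)^n}{\Gamma(ns)} .
\]
By \eqref{eq:asymp}, the period is a polynomial in $\log t$ up to $O(t^\epsilon)$. The polar part of its Mellin transform at $s=0$ determines this polynomial. Hence
\[
\int_{C_t}\Omega_t=5n\cdot\operatorname*{Res}_{s=0}\Bigl(t^{-s}\,a(s)\,\frac{\Gamma(1+s)^n}{\Gamma(1+ns)}\,\frac{ds}{s^{n+1}}\Bigr)+O(t^\epsilon).
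\]
The quotient of Gamma functions is the one familiar from toric hypersurfaces. The additional factor $a(s)$ is an entry of the matrix $P(s)$, whose noncommuting coefficients gave the obstruction in Section \ref{sc:proof1}.

\section{Multiple zeta values and mixed Tate motives}\label{sc:last}

\begin{proof}[Proof of Corollary \ref{cr:mzv}]
(1) Let $\kappa\in I^j(\Pi_m)$ be the word of $\zeta(k_1,\dots,k_r)$, and put $e:=(2\pi i)^{-j}\kappa$. The structure $\gen e$ is the realization of a cyclic $\cU$-module with degrees between $0$ and $j\le m$. Hence it is a quotient of $\mathbf M_m(-j)$. Theorem \ref{th:main2} gives a surjection $\gen\Omega\to\gen e(j-n)$.

This surjection maps the line $\bC\Omega$ onto $\bC e$. Both $\Omega$ and $e$ are rational in the top weight quotient, so after a rational rescaling $\Omega$ maps to $e$. By (M2), the straight path is a rational linear form on $\gen e$ with value $\zeta(k_1,\dots,k_r)/(2\pi i)^j$ on $e$. We pull it back to $\gen\Omega$, and extend it to a rational linear form $\gamma$ on $H$. Then $P_\gamma(0)=\gamma(\Omega)$ has the required value.

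(2) Let $A$ be a finite-dimensional graded $\cU$-module, with generators of degrees $e_1,\dots,e_r$. Every integer at least $8$ is a sum of threes and fives. For large $d$, we can therefore choose words $\nu_1,\dots,\nu_r\in\cU$ such that $\nu_l$ has degree $e_l-d$ and ends with the letter $\sigma_{2l+1}$. The last letters are distinct, so these words freely generate a left ideal. This ideal surjects onto $A(d)$. For large $m$, the surjection kills all elements of degree less than $-m$. Thus $A(d)$ is a subquotient of $\cU/\cU^{<-m}$, and Theorem \ref{th:main2} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sharp}]
Let $A=\bigoplus_{j=0}^nA^j$ be the $\cU$-module corresponding to $H$, and let $e$ span $A^n$. Then $Ne$ spans $A^{n-1}$. By full faithfulness in (M1), the $\sigma_r$ commute with $N$, and are skew for the intersection pairing $(\,,)$. This pairing is perfect and $(-1)^n$-symmetric, and $N$ is skew for it.

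Since $n\le9$, the only commutator of two generators which can act nontrivially is $[\sigma_3,\sigma_5]$. It can do so only for $n=8$ or $9$, and it is determined by its value on $e$. This value lies in $A^{n-8}$, which is dual to $A^8=\bQ N^{n-8}e$. We have
\[
(\sigma_3\sigma_5e,N^{n-8}e)=(e,N^{n-8}\sigma_5\sigma_3e)=(-1)^n(N^{n-8}\sigma_5\sigma_3e,e)=(\sigma_5\sigma_3e,N^{n-8}e).
\]
Hence $[\sigma_3,\sigma_5]e=0$, and the image $R$ of $\cU$ in $\operatorname{End}(A)$ is commutative. By the last statement of (M1), $H$ is of Gamma type.
\end{proof}

\end{document}
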